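\documentclass[10pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\blue}{\mathrm{blue}}

\title{Quasi-polylogarithmic bounds for the Erd\H{o}s--Hajnal problem\\ on locally Ramsey graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and Hajnal asked for the least $m$ such that, in some $n$-vertex graph, any $m$ vertices contain both a clique and an independent set of size $\log n$. In particular, they asked whether $m=(\log n)^3$ is possible. We show that it is not, and that no fixed power of $\log n$ suffices. We also construct graphs achieving $m=(\log n)^{O(\log\log n)}$. Together these results place $\log m$ between $(\log\log n)^{3/2-o(1)}$ and $O((\log\log n)^2)$, improving the lower bound of Alon and Sudakov and the upper bound of Alon, Buci\'c and Sudakov. The same bounds hold for any fixed number of colors, while the bipartite version of the problem has a polylogarithmic answer.
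\end{abstract}

\section{Introduction}

A graph is \emph{$(m,k)$-locally Ramsey} if every set of $m$ of its vertices contains both a clique and an independent set of size at least $k$. We write $m_n(k)$ for the least $m$ such that some $n$-vertex graph is $(m,k)$-locally Ramsey.

Every $n$-vertex graph has a clique or an independent set of size $\frac12\log_2 n$ by a theorem of Erd\H{o}s and Szekeres \cite{ESz}, and Erd\H{o}s \cite{E47} showed that this is tight up to a constant factor. Erd\H{o}s and Hajnal asked whether sets of logarithmic size, of both kinds, can be made to appear in every small part of a graph (see \cite{E91} and \cite[Problem 805]{Bloom}).

\begin{prob}\label{prob}
Estimate $m_n(\log n)$. In particular, is $m_n(\log n)\le(\log n)^3$?
\end{prob}

Random graphs only give an upper bound which is a power of $n$. The best earlier bounds known to us are
\[
\Omega\left(\frac{(\log n)^3}{\log\log n}\right)\le m_n(\log n)\le 2^{2^{(\log\log n)^{1/2+o(1)}}}.
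\]
The lower bound is due to Alon and Sudakov \cite{AS}. They showed that a graph with this local property has independent sets of size about $(\log n)^2/\log\log n$, and a union of fewer than $\log n$ independent sets has no clique of size $\log n$. The upper bound is due to Alon, Buci\'c and Sudakov \cite{ABS}, who alternated lexicographic products with random perturbations. These bounds do not decide the question about $(\log n)^3$, nor whether any polylogarithmic value is possible. We answer both questions in the negative and determine the scale on which $m_n(\log n)$ grows.

\begin{thm}\label{main}
For all sufficiently large $n$,
\[
(\log n)^{\frac15\sqrt{\log\log n/\log\log\log n}}\le m_n(\log n)\le(\log n)^{5\log\log n}.
\]
In particular, $m_n(\log n)=\exp\big((\log\log n)^{\Theta(1)}\big)$, and it grows faster than every fixed power of $\log n$.
\end{thm}

Theorem \ref{main} is the case $k=\lceil\log n\rceil$ of the next two results. In particular, the base of the logarithm in Problem \ref{prob} plays no role.

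\begin{thm}\label{lower}
Let $n$ be sufficiently large, let $\ell=\log\log n$, and let $\exp(\ell^{2/3})\le k\le\exp(\ell^2)$. Every $n$-vertex graph has an induced subgraph on at least $k^{\frac15\sqrt{\ell/\log\ell}}$ vertices whose clique number or independence number is less than $k$.
\end{thm}

\begin{thm}\label{upper}
Let $n,k\ge2$ be integers and let $t=\lceil\log_2n\rceil+1$. Then $m_n(k)\le(2^{11}kt^2)^{\lceil\log_2k\rceil}$.
\end{thm}

The proof of Theorem \ref{lower} builds on the argument by which Buci\'c, Fox and Pham \cite{BFP} showed that the Erd\H{o}s--Hajnal property implies the polynomial R\"odl property. They count homogeneous sets in two ways. Sampling shows that there are many of them if small sets tend to contain one. The Kleitman--Winston method \cite{KW} shows that there are few if each chosen vertex substantially shrinks the set of candidates for the next.

We make the same comparison, with two changes. First, our samples consist of whole blocks of vertices, each already known to have small clique number. This lets us iterate, multiplying the size of the blocks by much more than their clique number. Second, the Kleitman--Winston method needs a density assumption on all large subsets, and the construction behind Theorem \ref{upper} shows that this cannot be arranged on the scale we need. We instead force the candidate sets to shrink by randomly reweighting the vertices, using a distribution supplied by a minimax argument. This is the main new ingredient.

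\medskip
\noindent\textbf{Organization and Notation.} Theorems \ref{lower} and \ref{upper} are proved in Section \ref{proofs}. Section \ref{ext} treats more colors and bipartite graphs, and Section \ref{conc} discusses the remaining gap. We view a graph as a red/blue coloring of a complete graph, and call a clique all of whose edges have color $\chi$ a \emph{$\chi$-clique}. The color other than $\chi$ is $\bar\chi$. For a measure $\mu$ on a finite set and a function $f$, we write $\mu(f)=\sum_x\mu(x)f(x)$, and $f\mu$ is the measure $x\mapsto f(x)\mu(x)$. Logarithms are natural unless a base is shown. Throughout, $c=2^{-16}$.

\section{Proofs}\label{proofs}

We start with the reweighting step. Let $\mu$ and $\nu$ be probability measures on finite sets $X$ and $Y$, and color each pair in $X\times Y$ red or blue. A \emph{$\Lambda$-pair} is a pair $(f,g)$ of functions $f:X\to[0,\Lambda]$ and $g:Y\to[0,\Lambda]$ with $\mu(f)=\nu(g)=1$. A \emph{$\Lambda$-reweighting} is a random $\Lambda$-pair $(f,g)$, taking finitely many values, such that $\E f(x)=\E g(y)=1$ for all $x\in X$ and $y\in Y$.

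For two pairs $Z=(f,g)$ and $W=(f',g')$ of nonnegative functions and a color $\chi$, put
\begin{equation}\label{uve}
u=\mu(ff'),\qquad v=\nu(gg'),\qquad
e_\chi=\sum_{(x,y)\text{ of color }\chi}\mu(x)f(x)f'(x)\,\nu(y)g(y)g'(y),
\end{equation}
and define $P_\chi(Z,W)=(uve_\chi)^{1/4}$. These quantities are symmetric in $Z$ and $W$, and increasing in each of the four functions. Since $e_\red+e_\blue=uv$, we have
\begin{equation}\label{trivial}
P_\chi(Z,W)\le\sqrt{uv}\le(u+v)/2.
\end{equation}
If $Z$ is a reweighting and $\mu(f')=\nu(g')=1$, then $\E u=\E v=1$, so $\E P_\chi(Z,W)\le1$. The first lemma says that, for one of the colors, a single reweighting beats this bound for all bounded $W$ at once. The idea is that an obstruction for one color can be used as a reweighting against an obstruction for the other.

\begin{lem}\label{reweight}
For every $\Lambda\ge64$ there are a color $\chi$ and a $2\Lambda$-reweighting $Z$ such that $\E P_\chi(Z,W)\le1-c$ for every $\Lambda$-pair $W$.
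\end{lem}

\begin{proof}
Let $\eta=2c$ and $\delta=\sqrt{8\eta}=1/64$. By compactness and uniform continuity, there is a finite family $\mathcal F$ of $\Lambda$-pairs with the following property: for each $\Lambda$-pair $W$, some $W'\in\mathcal F$ satisfies $|P_\chi(Z,W)-P_\chi(Z,W')|\le c$ for both colors and all $2\Lambda$-pairs $Z$. It therefore suffices to find $\chi$ and a $2\Lambda$-reweighting $Z$ with $\E P_\chi(Z,W)<1-\eta$ for all $W\in\mathcal F$. Suppose there are none.

Fix $\chi$. A mixture of reweightings is a reweighting, so the vectors $(\E P_\chi(Z,W))_{W\in\mathcal F}$ form a convex set. This set misses the open convex set of vectors with all coordinates below $1-\eta$. A separating hyperplane gives a random element $W_\chi$ of $\mathcal F$ such that
\begin{equation}\label{obstruction}
\E P_\chi(Z,W_\chi)\ge1-\eta\quad\text{for every $2\Lambda$-reweighting $Z$ independent of $W_\chi$.}
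\end{equation}

We first show that $W_\chi=(f,g)$ is close to being a reweighting itself. Let $\bar f=\E f$, let $U=\{x:\bar f(x)>1\}$, and let $h=1_U-\mu(U)$. Then $|h|\le1$ and $\mu(h)=0$, so $(1\pm h,1)$ with a uniformly random sign is a $2$-reweighting. For $|z|\le1$ we have $(\sqrt{1+z}+\sqrt{1-z})/2\le1-z^2/8$. Thus \eqref{trivial} and \eqref{obstruction} give $\E[\mu(hf)^2]\le8\eta$, and so $\mu(h\bar f)\le\delta$. Since $\mu(h\bar f)=\mu(1_U(\bar f-1))$, it follows that $\mu(\min(\bar f,1))\ge1-\delta$.

Now define
\[
\tilde f=\frac{(1-\delta)f}{\max(\bar f,1)},\qquad r=1-\E\tilde f,\qquad
\hat f=\tilde f+\big(1-\mu(\tilde f)\big)\frac{r}{\mu(r)}.
\]
As $\E\tilde f=(1-\delta)\min(\bar f,1)$, we have $\delta\le r\le1$ and $\mu(r)\le2\delta$. Moreover, $\mu(\hat f)=1$, $\E\hat f=1$ and $0\le\hat f\le\Lambda+1/\delta\le2\Lambda$. Define $\tilde g$ and $\hat g$ in the same way. Then $\hat W_\chi=(\hat f,\hat g)$ is a $2\Lambda$-reweighting, and $\tilde W_\chi=(\tilde f,\tilde g)$ is pointwise at most both $W_\chi$ and $\hat W_\chi$.

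Take $W_\red$ and $W_\blue$ to be independent, and let $\tilde u,\tilde v,\tilde e_\red,\tilde e_\blue$ be the quantities \eqref{uve} for $\tilde W_\red$ and $\tilde W_\blue$. For each color, the function $\E\tilde f$ takes values in $[0,1]$ and has mean at least $1-2\delta$. Hence $\E\tilde u\ge1-4\delta$, and likewise $\E\tilde v\ge1-4\delta$.

Fix $\chi$ again, and let $u,v,e_\red,e_\blue$ be the quantities \eqref{uve} for $\hat W_{\bar\chi}$ and $W_\chi$. Each is at least its counterpart with a tilde, and $\E u=\E v=1$. Writing $\sigma=(u+v)/2$, and reading $0/0$ as $0$, we have
\[
P_\chi(\hat W_{\bar\chi},W_\chi)\le\big(\sigma^2(\sigma^2-e_{\bar\chi})\big)^{1/4}\le\sigma-\frac{e_{\bar\chi}}{4\sigma}.
\]
By \eqref{obstruction}, $\E[e_{\bar\chi}/\sigma]\le4\eta$. The Cauchy--Schwarz inequality then gives $\E\sqrt{\tilde e_{\bar\chi}}\le\E\sqrt{e_{\bar\chi}}\le2\sqrt\eta$. This holds for both choices of $\chi$, so
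\[
\E\sqrt{\tilde u\tilde v}\le\E\sqrt{\tilde e_\red}+\E\sqrt{\tilde e_\blue}\le4\sqrt\eta.
\]
Finally, $uv=\tilde u\tilde v+(u-\tilde u)v+\tilde u(v-\tilde v)$. Using \eqref{trivial}, \eqref{obstruction} and Cauchy--Schwarz once more, we obtain
\[
1-\eta\le\E\sqrt{uv}\le4\sqrt\eta+2\sqrt{4\delta}=4\sqrt\eta+\frac12,
\]
which is false for $\eta=2^{-15}$.
\end{proof}

Let $V_1,\dots,V_M$ be disjoint nonempty sets of vertices in a red/blue complete graph, carrying probability measures $\mu_1,\dots,\mu_M$. For $I\subseteq[M]$, let $\rho_\chi(I)$ be the probability that independent samples $x_i\sim\mu_i$, $i\in I$, form a $\chi$-clique. If $\tau$ is a red/blue coloring of the pairs of $[M]$, let $\tau_\chi(I)$ be the number of pairs in $I$ to which $\tau$ gives color $\chi$.

The next lemma is our upper bound on the number of cliques. Note that a pair with $\tau$-color $\chi$ makes $\chi$-cliques \emph{less} likely. A regularity lemma such as that of Duke, Lefmann and R\"odl \cite{DLR} gives bounds of this kind, but shrinks the sets by a factor doubly exponential in $M$. For us it is essential that the loss is only singly exponential.

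\begin{lem}\label{count}
Let $M\ge2$ and let $V_1,\dots,V_M$ be as above. There are probability measures $\mu_i$ on $V_i$, with $\mu_i(x)\le e^{3M^3}/|V_i|$ for all $x\in V_i$, and a red/blue coloring $\tau$ of the pairs of $[M]$ such that
\[
\rho_\chi(I)\le3(2M)^{|I|}e^{-c\tau_\chi(I)}
\]
for both colors $\chi$ and all nonempty $I\subseteq[M]$.
\end{lem}

\begin{proof}
Let $\Lambda=e^{2M^2}$. Starting with the uniform measures, we run rounds $i=1,\dots,M$. Round $i$ has a step $(i,j)$ for each $j=i+1,\dots,M$. In step $(i,j)$ we apply Lemma \ref{reweight} to the current measures $\mu_i$ and $\mu_j$, and let $\tau(ij)$ be the color it supplies. We then draw $(f,g)$ from the reweighting it supplies, and replace $\mu_i$ by $f\mu_i$ and $\mu_j$ by $g\mu_j$. At the end of round $i$ we sample a vertex $x_i\sim\mu_i$.

Each measure is reweighted $M-1$ times, so always $\mu_i(x)\le(2\Lambda)^{M-1}/|V_i|\le e^{3M^3}/|V_i|$. The measure $\mu_i$ does not change after round $i$, and the sampled vertices have no influence on the steps. So, conditioned on the outcomes of all the steps, the vertices $x_i$ are independent and distributed according to the final measures.

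Fix $I$ and $\chi$. We follow the candidates for extending a $\chi$-clique. At any time, for $j\in I$ with $x_j$ not yet sampled, let $C_j$ be the set of vertices in $V_j$ joined in color $\chi$ to all previously sampled $x_l$ with $l\in I$. Let $w_j=1_{C_j}$, with one exception. During a round $i\in I$, just after each step $(i,j)$ with $j\in I$, we multiply $w_i$ by $d_j^{1/2}$, where
\[
d_j(x)=\frac{\mu_j(\{y\in C_j:xy\text{ has color }\chi\})}{\mu_j(C_j)}\qquad(x\in V_i).
\]
Here $\mu_j$ is the updated measure, and $d_j=0$ if the denominator vanishes. All weights lie in $[0,1]$. Set $\Phi=0$ if the vertices $x_l$, $l\in I$, sampled so far do not form a $\chi$-clique. Otherwise set
\[
\Phi=\prod_{j\in I:\ x_j\text{ not yet sampled}}\mu_j(w_j)^{1/2}.
\]
Initially $\Phi=1$, and at the end $\Phi$ is the indicator that $(x_i)_{i\in I}$ is a $\chi$-clique. Once $\Phi=0$, it almost surely stays zero. We now check, conditioning on the past, how a positive value of $\Phi$ changes.

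\emph{A step with at most one index in $I$.} At most one of the numbers $\mu_j(w_j)$ changes, and its expectation is preserved. By Jensen's inequality, $\Phi$ does not increase in expectation.

\emph{A step $(i,j)$ with $i,j\in I$.} Let $W=(f',g')$, where $f'=w_i/\mu_i(w_i)$ and $g'=w_j/\mu_j(w_j)$. Let $Z=(f,g)$ be the pair drawn, and use the notation \eqref{uve} for the measures before the step. The step multiplies $\mu_j(w_j)$ by $v$. If $v>0$, it multiplies $\mu_i(w_i)$ by
\[
\mu_i(ff'd_j^{1/2})\le\mu_i(ff')^{1/2}\mu_i(ff'd_j)^{1/2}=(ue_\chi/v)^{1/2}.
\]
So $\Phi$ is multiplied by at most $(uve_\chi)^{1/4}=P_\chi(Z,W)$, which has expectation at most $1$. If $\Phi\ge\Lambda^{-1/2}$, then $\mu_i(w_i),\mu_j(w_j)\ge1/\Lambda$, so $W$ is a $\Lambda$-pair. If in addition $\tau(ij)=\chi$, the expectation is at most $1-c\le e^{-c}$.

\emph{Sampling $x_i$.} Nothing changes if $i\notin I$. Suppose $i\in I$. For $j>i$, the measure $\mu_j$ has not changed since step $(i,j)$. Hence, in terms of the sets $C_j$ before sampling, the new value of $\Phi$ is
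\[
1_{C_i}(x_i)\prod_{j\in I,\ j>i}\big(\mu_j(C_j)d_j(x_i)\big)^{1/2}=w_i(x_i)\prod_{j\in I,\ j>i}\mu_j(C_j)^{1/2}.
\]
Since $\E w_i(x_i)=\mu_i(w_i)\le\mu_i(w_i)^{1/2}$, again $\Phi$ does not increase in expectation.

Let $T$ be the number of pairs in $I$ that have so far received $\tau$-color $\chi$. Recall that $\tau(ij)$ is determined before the reweighting in step $(i,j)$ is drawn. By the above, $e^{cT}\Phi$ can increase in expectation only at a step which increases $T$ and starts with $\Phi<\Lambda^{-1/2}$. There are at most $M^2/2$ steps, and each such increase is at most $e^{cM^2/2}\Lambda^{-1/2}$. Therefore, for the final measures,
\[
\E\big[e^{c\tau_\chi(I)}\rho_\chi(I)\big]\le1+\tfrac12M^2e^{cM^2/2-M^2}\le2.
\]
Summing over both colors and all nonempty $I$ gives
\[
\E\sum_{\chi}\sum_{I\ne\emptyset}(2M)^{-|I|}e^{c\tau_\chi(I)}\rho_\chi(I)\le4\left(\Big(1+\frac1{2M}\Big)^M-1\right)\le4(e^{1/2}-1)<3.
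\]
Any outcome for which this sum is less than $3$ has the required property.
\end{proof}

The matching lower bound on the number of cliques comes from sampling, as in \cite{BFP}. We sample one block from each $V_i$. A clique taking one vertex from each of several blocks does not see the dependence between vertices of the same block.

\begin{lem}\label{sample}
Consider a family of $s$-element vertex sets, called blocks, such that every set of $N$ vertices contains a block. Let $\mu_1,\dots,\mu_M$ be probability measures on disjoint sets $V_1,\dots,V_M$, with $\mu_i(x)\le1/(2N)$ for all $i$ and $x$, and let $\chi$ be a color. Then there are blocks $S_i\subseteq V_i$ such that, whenever $I\subseteq[M]$ is nonempty and some $\chi$-clique meets $S_i$ for every $i\in I$,
\[
\rho_\chi(I)\ge(4sM)^{-|I|}.
\]
\end{lem}

\begin{proof}
Fix $i$. Give the blocks $S\subseteq V_i$ nonnegative weights $\lambda_S$ of maximum total $\lambda$, subject to $\sum_{S\ni x}\lambda_S\le\mu_i(x)$ for all $x\in V_i$. By maximality, the set of vertices where this inequality is strict contains no block. It thus has fewer than $N$ elements, and measure at most $1/2$. Summing over the other vertices shows that $s\lambda\ge1/2$. Let $S_i$ be a random block, equal to $S$ with probability $\lambda_S/\lambda$. Each $x\in V_i$ lies in $S_i$ with probability at most $2s\mu_i(x)$.

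Make these choices independently. The expected number of $\chi$-cliques consisting of one vertex from each $S_i$ with $i\in I$ is at most $(2s)^{|I|}\rho_\chi(I)$. The sum of this over all nonempty $I$ with $\rho_\chi(I)<(4sM)^{-|I|}$ is at most $\sum_{I\neq\emptyset}(2M)^{-|I|}\le e^{1/2}-1<1$. So for some choice of blocks, no such $I$ has such a clique.
\end{proof}

Comparing the two bounds gives the following more precise form of Theorem \ref{lower}. Its two outcomes are asymmetric because we have no control over the coloring $\tau$. The induction is in the spirit of the product argument of Erd\H{o}s and Hajnal \cite{EH}.

\begin{thm}\label{precise}
Let $M\ge K\ge2$ and $a,b\ge0$ be integers, and let $D\ge1+2c^{-1}\log(24M^{a+b+2})$. Every red/blue complete graph with at least $2^{6M^3(a+b)}$ vertices contains
\begin{itemize}
\item a set of $M^a$ vertices in which every red clique has size at most $(DK)^a$, or
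\item a set of $K^b$ vertices in which every blue clique has size at most $D^b$.
\end{itemize}
\end{thm}

\begin{proof}
Call such sets a \emph{red block of order $a$} and a \emph{blue block of order $b$}, respectively. We keep $M,K,D$ fixed and use induction on $a+b$. If $a=0$ or $b=0$, a single vertex works.

Let $a,b\ge1$ and suppose that neither set exists. Put $N=2^{6M^3(a+b-1)}$. By induction, any $N$ vertices contain both a red block of order $a-1$ and a blue block of order $b-1$. Since $3Me^{3M^3}\le2^{6M^3}$, there are disjoint sets $V_1,\dots,V_M$, each of size at least $2Ne^{3M^3}$. Lemma \ref{count} gives a coloring $\tau$ and measures $\mu_i$ with $\mu_i(x)\le1/(2N)$.

For either color $\chi$, we may now apply Lemma \ref{sample} to the blocks of color $\chi$ just described. Their size is some $s\le M^{a+b}$. We obtain blocks $S_1,\dots,S_M$. If a $\chi$-clique meets $S_i$ for every $i\in I$, where $I\neq\emptyset$, then
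\[
(4sM)^{-|I|}\le\rho_\chi(I)\le3(2M)^{|I|}e^{-c\tau_\chi(I)},
\]
and therefore
\begin{equation}\label{compare}
\tau_\chi(I)\le c^{-1}|I|\log(24sM^2)\le|I|(D-1)/2.
\end{equation}

Suppose first that $\tau$ has no blue clique of size $K$, and take $\chi=\red$. The union of all $M$ blocks has $M^a$ vertices. Consider a nonempty red clique in this union, and let $I$ index the blocks it meets. By \eqref{compare}, the red graph of $\tau$ on $I$ has average degree at most $D-1$. By Tur\'an's theorem, $\tau$ has a blue clique of size at least $|I|/D$, so $|I|\le DK$. Our red clique has at most $(DK)^{a-1}$ vertices in each block, and hence at most $(DK)^a$ in all. So the union is a red block of order $a$, a contradiction.

Suppose instead that $\tau$ has a blue clique $J$ of size $K$, and take $\chi=\blue$. The union of the blocks $S_i$ with $i\in J$ has $K^b$ vertices. If a blue clique in this union meets the blocks indexed by $I\subseteq J$, then $\tau_\blue(I)=\binom{|I|}2$, so $|I|\le D$ by \eqref{compare}. The clique therefore has at most $D\cdot D^{b-1}$ vertices. So the union is a blue block of order $b$, again a contradiction.
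\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $M=\lfloor e^{\ell/4}\rfloor$, $K=\lceil\exp(\sqrt{\ell\log\ell})\rceil$ and $D=\ell^4$. Let $a$ and $b$ be the largest integers with $(DK)^a<k$ and $D^b<k$. Then $a,b\le\log k\le\ell^2$. Hence, for large $n$, we have $M\ge K\geq 2$,
\[
1+2c^{-1}\log(24M^{a+b+2})=O(\ell^3)\le D,\qquad\text{and}\qquad 6M^3(a+b)\le12\ell^2e^{3\ell/4}\le e^\ell=\log n.
\]
So Theorem \ref{precise} applies. It gives either $M^a$ vertices with no red clique of size $k$, or $K^b$ vertices with no blue clique of size $k$. Since $\log k\ge\ell^{2/3}$,
\[
a=(1-o(1))\frac{\log k}{\sqrt{\ell\log\ell}}\qquad\text{and}\qquad b=(1-o(1))\frac{\log k}{4\log\ell}.
\]
Both $M^a$ and $K^b$ therefore equal $k^{(1/4-o(1))\sqrt{\ell/\log\ell}}$, which exceeds the claimed bound.
\end{proof}

We turn to the construction for Theorem \ref{upper}. Fix $n,k\ge2$, and put
\[
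t=\lceil\log_2n\rceil+1,\qquad p=\frac1{4kt},\qquad R=\frac{64t}{p}=2^8kt^2.
\]
Identify the vertices $1,\dots,n$ with distinct leaves of a rooted binary tree in which every root-to-leaf path has $t$ nodes. For each vertex $x$ and each node $z$ of the tree, let $\xi(x,z)$ be $1$ with probability $p$ and $0$ otherwise, all independently. For $x<y$, color $xy$ red if the sum of $\xi(x,z)$ over the nodes $z$ on the path from the root to $y$ is odd, and blue otherwise.

Thus each vertex runs its own copy of the broadcast process on the tree (see \cite{EKPS}). Noise on a tree-like structure is also the basis of the construction in \cite{ABS}. The difference is that here the noise acts at every node, and so it can recolor a whole subtree at once.

\begin{lem}\label{tree}
With positive probability, the following holds for every integer $w\ge1$ and both colors $\chi$. If $A$ and $B$ are sets of $s=2Rw$ vertices each, with $\max A<\min B$, then there are $A'\subseteq A$ and $B'\subseteq B$ such that $|A'|\ge ps/4$, $|B'|\ge w$, and each $x\in A'$ is joined in color $\chi$ to all but at most $|B'|/(2k)$ vertices of $B'$.
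\end{lem}

\begin{proof}
Fix $w,A,B$ and $\chi$. We remove sets $B_1,\dots,B_R$ from $B$ in turn. At stage $i$, take a node $z_i$ of greatest depth whose subtree contains at least $w$ remaining elements of $B$, and let $B_i$ consist of these elements. Since the tree is binary, $w\le|B_i|\le2w$, so all $R$ stages can be carried out. Let $T_i$ be the set of nodes on the paths from $z_i$ to the elements of $B_i$, including the ends.

Call $x\in A$ \emph{$i$-good} if it is joined in color $\chi$ to all but at most $|B_i|/(2k)$ vertices of $B_i$. Let $\mathcal E_i$ be the event that fewer than $ps/4$ vertices of $A$ are $i$-good. It suffices that some $\mathcal E_i$ fails to occur.

Condition on all the variables $\xi(x,z)$ with $z\notin T_i$. For $j>i$, no element of $B_j$ lies in the subtree of $z_i$, so the paths from the root to $B_j$ avoid $T_i$. The conditioning thus determines $\mathcal E_j$ for all $j>i$.

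For each $x\in A$, the conditioning also determines the sum of $\xi(x,z)$ over the nodes strictly above $z_i$. With probability at least $p$, adding $\xi(x,z_i)$ gives the parity corresponding to $\chi$. Independently of this, consider the proportion of $y\in B_i$ such that $\xi(x,z)\ne0$ for some node $z$ strictly below $z_i$ on the path to $y$. Its expectation is at most $tp=1/(4k)$, so with probability at least $1/2$ it is at most $1/(2k)$. Hence each $x\in A$ is $i$-good with conditional probability at least $p/2$, independently for different $x$. By the Chernoff bound, the conditional probability of $\mathcal E_i$ is at most $e^{-ps/16}$.

It follows that all of $\mathcal E_1,\dots,\mathcal E_R$ occur with probability at most $e^{-Rps/16}=e^{-4ts}$. For given $s$ there are at most $2n^{2s}\le2e^{2ts}$ choices of $A,B,\chi$. The total failure probability is therefore at most $\sum_{s\ge2R}2e^{-2ts}<1$.
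\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Fix a coloring as in Lemma \ref{tree} and a color $\chi$, and let $F=8R=2^{11}kt^2$. We show by induction that, for $0\le j\le\lceil\log_2k\rceil$, any $F^j$ vertices contain a $\chi$-clique of size $2^j$. This is trivial for $j=0$.

Let $j<\lceil\log_2k\rceil$, so that $2^j<k$, and consider a set of $F^{j+1}$ vertices. Split it into a lower half $A$ and an upper half $B$. Each has size $2Rw$ with $w=2F^j$. Lemma \ref{tree} gives $A'$ and $B'$ with $|A'|\ge pRF^j\ge F^j$ and $|B'|\ge2F^j$. By induction, $A'$ contains a $\chi$-clique $Q$ of size $2^j$. At most $2^j|B'|/(2k)\le|B'|/2$ vertices of $B'$ fail to be joined to all of $Q$ in color $\chi$. At least $F^j$ vertices of $B'$ remain, and they contain a second $\chi$-clique of size $2^j$. Its union with $Q$ is the required clique.
\end{proof}

For $k=\lceil\log n\rceil$, the logarithm of the bound in Theorem \ref{upper} is $(3/\log2+o(1))(\log\log n)^2$, and $3/\log2<5$. Together with Theorem \ref{lower}, this proves Theorem \ref{main}.

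\section{Extensions: colorings and bipartite graphs}\label{ext}

\noindent\textbf{Edge-colorings.}
For $q\ge2$, let $m_n(k;q)$ be the least $m$ such that, in some $q$-coloring of the edges of $K_n$, any $m$ vertices contain a clique of size $k$ in each of the $q$ colors.

\begin{thm}\label{colors}
For $n,k,q\ge2$ and $t=\lceil\log_2n\rceil+1$, we have $m_n(k)\le m_n(k;q)\le(2^{11}qkt^2)^{\lceil\log_2k\rceil}$. In particular, the bounds of Theorem \ref{main} hold for each fixed number of colors.
\end{thm}

\begin{proof}
For the lower bound, merge all colors but one. For the upper bound, put $p=1/(4qkt)$ and $R=64t/p$. Let $\xi(x,z)\in\mathbb Z_q$ take each nonzero value with probability $p$. For $x<y$, color $xy$ by the sum in $\mathbb Z_q$ of the $\xi(x,z)$ along the path to $y$. Each value of $\xi(x,z)$ has probability at least $p$, and $\xi(x,z)\ne0$ with probability at most $1/(4kt)$. These are the only properties of the distribution used in Lemma \ref{tree}. The union bound becomes $\sum_{s\ge2R}qe^{-2ts}<1$. The proof of Theorem \ref{upper} then applies unchanged, with $F=8R=2^{11}qkt^2$.
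\end{proof}

\noindent\textbf{Bipartite graphs.}
If cliques are replaced by complete bipartite graphs, one application of Lemma \ref{tree} is enough, and the analog of Theorem \ref{lower} fails.

\begin{prop}\label{bip}
Let $n,k\ge2$ and $t=\lceil\log_2(2n)\rceil+1$. There is a red/blue coloring of $K_{n,n}$ in which any two sets of $2^{10}k^2t^2$ vertices, one from each side, span both a red and a blue $K_{k,k}$.
\end{prop}

\begin{proof}
Take a coloring on $2n$ vertices as in Lemma \ref{tree}, and keep the edges between the first $n$ and the last $n$ vertices. Given two sets and a color $\chi$, apply the lemma with $w=2k$, so that $s=2^{10}k^2t^2$. Then $|A'|\ge64tk\ge k$. Any $k$ vertices of $A'$ are all joined in color $\chi$ to at least $|B'|/2\ge k$ common vertices of $B'$.
\end{proof}

For $k=\lceil\log n\rceil$, sets of size $O((\log n)^4)$ therefore suffice in the bipartite setting. So the growth in Theorem \ref{main} cannot be explained by an obstruction between just two sets of vertices.

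\section{Concluding Remarks}\label{conc}

We have not determined the exponent in $\log m_n(\log n)=(\log\log n)^{\Theta(1)}$. Our bounds place it between $3/2$ and $2$.

The loss in the lower bound comes from the coloring $\tau$ in Lemma \ref{count}. If $\tau$ could always be taken monochromatic, then we could use all $M$ blocks in both cases of the proof of Theorem \ref{precise}, while the clique number would grow by a factor of only $D$. This would give $\log m_n(\log n)=\Omega\big((\log\log n)^2/\log\log\log n\big)$, which nearly matches the construction. For an arbitrary $\tau$ we have to balance the two cases through the parameter $K$, and this produces the square root in Theorem \ref{lower}. It would be interesting to know whether this loss is necessary.

\end{document}
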